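\documentclass[11pt]{article}
\usepackage[a4paper,total={5.8in,8.4in}]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\norm}[1]{\lVert#1\rVert}

\title{Degenerations of $G_2$-manifolds and $\Z_2$-harmonic 1-forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a converse to the Joyce-Karigiannis resolution of $G_2$-orbifolds: if smooth torsion-free $G_2$-manifolds converge in the Gromov-Hausdorff sense to an orbifold with $A_1$ singularities along a closed 3-manifold $L$, then $L$ carries a non-zero $\Z_2$-harmonic 1-form. This form is a subsequential limit of the rescaled periods of Eguchi-Hanson bubbles. As an application, there are compact $G_2$-orbifolds with only $A_1$ singularities which are not limits of smooth $G_2$-manifolds.
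\end{abstract}

\tableofcontents

\section{Introduction}

A $G_2$-manifold is a 7-manifold with a positive 3-form $\phi$ which is parallel for the metric $g$ that it determines. Such metrics are Ricci-flat, so their non-collapsed limits are smooth outside a set of codimension four \cite{CN}. We study the simplest singularity of this codimension, whose model is
\[
\K=\R^3\times(\R^4/\pm1).
\]

\begin{definition}
Let $(Y_i,\phi_i)$ be complete smooth $G_2$-manifolds converging in the pointed Gromov-Hausdorff sense to a 7-dimensional Riemannian orbifold $Y$. We call this an \emph{$A_1$ degeneration along $L$} if $L$ is a compact connected component of the singular set of $Y$, and the tangent cone at every point of $L$ is $\K$.
\end{definition}

After passing to a subsequence, the $\phi_i$ converge to a parallel $G_2$-form on $Y$, for which $L$ is a totally geodesic associative 3-manifold. Several lines of work relate these degenerations to harmonic 1-forms on $L$.

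\begin{itemize}
\item Joyce's first compact examples \cite{Jo} resolve flat orbifolds by gluing in Eguchi-Hanson spaces. Joyce and Karigiannis \cite{JK} resolve the quotient of a compact $G_2$-manifold by an involution, provided that the singular locus has a nowhere vanishing harmonic 1-form, possibly twisted by a flat real line bundle. The form prescribes the periods of the Eguchi-Hanson fibers.

\item In Donaldson's adiabatic picture of coassociative fibrations \cite{Do}, the period of a vanishing cycle changes sign around a link in the base. This suggests allowing two-valued forms with a branch locus.

\item M-theory describes the deformations of such a singularity by a gauge theory on $L$, whose spectral data are multivalued harmonic 1-forms; see Acharya \cite{Ac} and Pantev-Wijnholt \cite{PW}.
\end{itemize}

Each of these starts from a fibration by Eguchi-Hanson spaces. They leave open whether a harmonic form is \emph{necessary} for $Y$ to be a limit of smooth $G_2$-manifolds. For Einstein 4-orbifolds, where the singularities are isolated, obstructions were found by Biquard \cite{Bi} and extended to Gromov-Hausdorff limits by Ozuch \cite{Oz}. In higher dimensions, the theory of Cheeger-Naber \cite{CN} and Jiang-Naber \cite{JN} bounds the size of the high curvature region. It does not compare bubbles over different points of $L$, which are infinitely far apart at the scale of the bubbles.

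\subsubsection*{Periods of Eguchi-Hanson bubbles}

The following notion is due to Taubes \cite{Ta}.

\begin{definition}
A \emph{$\Z_2$-harmonic 1-form} on $L$ is a H\"older continuous section $\V$ of $T^*L/\pm1$ with finite Dirichlet energy, whose local lifts on $\{\V\ne0\}$ are smooth, closed and coclosed.
\end{definition}

Suppose that a smooth family of 2-spheres in $Y_i$ is parametrized by an open subset of $L$. Integrating $\phi_i$ over the spheres gives a closed 1-form on this subset, defined up to sign, which we call the \emph{period form}.

\begin{theorem}\label{main}
For every $A_1$ degeneration along $L$, there is a non-zero $\Z_2$-harmonic 1-form $\V$ on $L$. More precisely, along a subsequence there are numbers $\lambda_i\to0$, open sets $\Omega_i\subset L$, and smooth families of 2-spheres $S_{i,q}\subset Y_i$, $q\in\Omega_i$, with the following properties.
\begin{enumerate}
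\item The period forms $\theta_i$, extended by zero, satisfy $\lambda_i^{-2}\theta_i\to\V$ in $L^2$.
\item For almost every $q$ with $\V(q)\neq0$, the spheres $S_{i,q}$ exist for large $i$ and converge to $q$. The spaces $(Y_i,\lambda_i^{-2}g_i)$, based on these spheres, converge smoothly to the product of $T_qL$ with the Eguchi-Hanson space of periods $\V(q)$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{obstruction}
If the induced metric on $L$ has positive Ricci curvature, there is no $A_1$ degeneration along $L$. There are compact $G_2$-orbifolds, with only $A_1$ singularities, which are not Gromov-Hausdorff limits of smooth $G_2$-manifolds.
\end{corollary}

\begin{remark}
We assume nothing about the topology of $Y_i$ or the rate of convergence. The form $\V$ may branch, so the necessary condition is weaker than the sufficient condition of \cite{JK}. Its zero set is 1-rectifiable and has finite length by \cite{Ta,Zh}.
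\end{remark}

\begin{remark}
Our strategy comes from the compactness theorem of Esfahani and Li \cite{EL} for Fueter sections of the Atiyah-Hitchin bundle. They use the exactness of the hyperk\"ahler forms to bound the energy of a section by its $L^2$-size. They then treat its projection to $T^*L/\pm1$ as an almost harmonic two-valued Sobolev function, and get regularity from Almgren's theory. We carry this out with the period form in place of the projected section. Li \cite{Li2} has recently used an energy bound of this type to extract multivalued harmonic forms from large mass monopoles. The new difficulty here is that the manifold itself degenerates, so that initially there is no bundle and no section.
\end{remark}

\subsubsection*{Plan of the paper}

In \textbf{Section \ref{sec:background}} we write the Hessian energy of a harmonic function as an exact form, and collect the results that we quote. \textbf{Section \ref{sec:examples}} gives examples and deduces Corollary \ref{obstruction}.

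In \textbf{Section \ref{sec:estimates}} we enclose the unknown part of $Y_i$ in a thin core of variable width and of volume $\lambda_i^4$. The main estimate (Proposition \ref{hessian}) says that the Hessian of a harmonic function is bounded, up to an error of $L^2$-norm $O(\lambda_i^2)$. We prove it by comparison with an orbifold obtained by replacing the core.

In \textbf{Section \ref{sec:convergence}} this estimate becomes a $W^{1,2}$-bound for a truncation of the periods, and we pass to the limit. \textbf{Section \ref{sec:questions}} lists some remaining problems.

\section{The geometry of the limit spaces}\label{sec:background}

\subsection{Energy formula}

Write $\psi=*\phi$.

\begin{lemma}\label{energy}
Let $u$ be a harmonic function on a $G_2$-manifold, and put $\beta=\iota_{\nabla u}\phi$ and $\beta'=\iota_{\nabla u}\psi$. Then
\[
d\beta+*d\beta'=0,\qquad C^{-1}|\nabla^2u|\le|d\beta|\le C|\nabla^2u|.
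\]
In particular $d\beta$ is coclosed, and $|d\beta|^2dvol=-d(\beta\wedge d\beta')$.
\end{lemma}

\begin{proof}
Let $H=\nabla^2u$ act on forms as a derivation. Since $\phi$ and $\psi$ are parallel, Cartan's formula gives $d\beta=H\cdot\phi$ and $d\beta'=H\cdot\psi$. In an eigenbasis, $H\cdot e^I=(\sum_{j\in I}H_{jj})e^I$. As $H$ is trace-free, this action anticommutes with $*$. Finally $H\mapsto H\cdot\phi$ is injective on symmetric tensors, because $G_2\subset SO(7)$.
\end{proof}

\subsection{The Eguchi-Hanson space}

The Eguchi-Hanson space $X_{EH}=T^*S^2$ is hyperk\"ahler and asymptotic to $\R^4/\pm1$. Up to scale, it is the only smooth hyperk\"ahler ALE metric with this asymptote \cite{Kr}. The norm of its curvature is largest on the zero section $S$. The sphere $S$ is strictly stable, and is the only closed minimal surface in $X_{EH}$ \cite{TW}. On $\R^3\times X_{EH}$ we have
\[
\phi=dx^{123}-\sum dx^j\wedge\omega_j,\qquad \psi=dvol_{X_{EH}}-\sum(*_3dx^j)\wedge\omega_j.
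\]
Let $\theta$ and $\theta'$ be the fiber integrals of $\phi$ and $\psi$ over $\R^3\times S\to\R^3$. Since $S$ is holomorphic for one of the complex structures,
\begin{equation}\label{model}
\theta=-\sum\Big(\int_S\omega_j\Big)dx^j,\qquad\theta'=*_3\theta,\qquad|\theta|=\operatorname{Area}(S).
\end{equation}

\subsection{Non-collapsed Ricci-flat metrics}

The curvature radius
\[
r(z)=\sup\{s>0:\ |Rm|\le s^{-2}\text{ on }B(z,s)\}
\]
is 1-Lipschitz. We use the following facts about Ricci-flat 7-manifolds, in regions where balls of radius at most $10$ have at least a third of the Euclidean volume.

\begin{itemize}
\item[(R1)] \cite{An,Co,CC1,CC2} Under Gromov-Hausdorff convergence, volumes converge, and the metrics converge smoothly on the regular set of the limit. Hence $r$ converges, if we put $|Rm|=\infty$ at singular points. A limit with constant volume ratio about a point is a metric cone. Suppose that harmonic functions on balls of radii tending to infinity have bounded gradients, whose Gram matrix tends in $L^1_{loc}$ to a constant matrix of rank $k$. Then the limit splits off $\R^k$, and the functions converge to affine functions on this factor.

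\item[(R2)] \cite{CN} For $0<s<4$ and $\rho\le4$,
\begin{equation}\label{CN}
\int_{B(z,\rho)}r^{-s}\le C_s\rho^{7-s}.
\end{equation}
A tangent cone of a limit which splits off $\R^3$ is $\R^3\times\R^4/\Gamma$, with $\Gamma$ acting freely on $S^3$. Also, a complete Ricci-flat 4-manifold with Euclidean volume growth is ALE \cite{BKN,CN}.

\item[(R3)] The Sobolev inequality, the $L^1$ and $L^2$ Poincar\'e inequalities and the Cheng-Yau gradient estimate hold with uniform constants; see \cite{CC1,SC}.

\item[(R4)] The refined Kato inequality of \cite{BKN} gives $\Delta|Rm|^{2/3}\ge-C|Rm|^{5/3}$ weakly, where $\Delta=\operatorname{div}\operatorname{grad}$.
\end{itemize}

\begin{lemma}[Hardy inequality]\label{hardy}
Let $B$ be a unit ball. For $h\ge0$ supported in $B$, put $Ih(z)=\int d(z,\cdot)^{-6}h$. Then $\int_{2B}r^{-2}(Ih)^2\le C\int h^2$. In particular $\int r^{-2}f^2\le C\int|\nabla f|^2$ for $f$ compactly supported in $B$.
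\end{lemma}

\begin{proof}
Split the domain into $B(z,r(z)/2)$ and dyadic annuli, and use \eqref{CN}. This gives $\int_{2B}d(z,\cdot)^{-6}r^{-s}\le Cr(z)^{1-s}$ for $s=2,3$. These two bounds are the hypotheses of Schur's test for the kernel $r(z)^{-1}d(z,z')^{-6}$ with weight $r^{-2}$. For the last claim, the Poincar\'e inequality on dyadic balls gives $|f|\le CI(|\nabla f|)$.
\end{proof}

\section{Examples}\label{sec:examples}

This section is not used in the proof of Theorem \ref{mainthm}.

\begin{example}[Branching]
Li \cite{Li1} constructed a complete Calabi-Yau metric on $\C^3$ with tangent cone $\C\times\C^2/\pm1$ at infinity, in which the fibers of $w=z_1^2+z_2^2+z_3^2$ are close to Eguchi-Hanson spaces for large $|w|$. Blowing down its product with $\R$ gives a degeneration to $\K$, with non-compact singular locus. The period form is a multiple of $\operatorname{Re}(\sqrt w\,dw)$. Near $w=0$ the geometry does not resemble $\R^3\times X_{EH}$ at any scale. So a local argument cannot produce spheres over all of $L$, and we must allow $\Omega_i\ne L$.
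\end{example}

\begin{example}[Positive Ricci curvature]
A $\Z_2$-harmonic 1-form satisfies
\[
\int_L|\nabla\V|^2+Ric(\V,\V)=0;
\]
see \cite[Section 5.2]{EL}. With Theorem \ref{mainthm}, this proves the first claim of Corollary \ref{obstruction}. It applies to the quotient by $\pm1$ of the Bryant-Salamon metric on the spinor bundle of $S^3$ \cite{BS}, where $L$ is a round sphere.
\end{example}

\begin{example}[Compact orbifolds]
For generic real $c_j$, consider the quintics
\[
X_t=\Big\{z_0^3\sum_1^4z_j^2+\sum_1^4c_jz_j^5=tz_0^5\Big\}\subset\mathbb{CP}^4 .
\]
The only singularity of $X_0$ is a node, and $X_t$ is smooth for small $t>0$. Complex conjugation preserves the Calabi-Yau metric. Together with a reflection of $S^1$, it defines a compact $G_2$-orbifold $(X_t\times S^1)/\Z_2$, with $A_1$ singularities along two copies of $X_t(\R)$; compare \cite{JK}.

By the work of Hein-Sun and the gluing results discussed in \cite[Appendix A]{HS}, the rescaled metrics converge smoothly to a Stenzel metric on $\{\sum w_j^2=1\}$, where $w_j=t^{-1/2}z_j/z_0$. One component $L_t$ of $X_t(\R)$ converges to the real sphere in this quadric. That sphere is compact and totally geodesic, so by \cite{TW} it is the round zero section of the Stenzel metric. Thus $L_t$ has positive Ricci curvature for small $t$, which proves the second claim of Corollary \ref{obstruction}.
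\end{example}

\section{A priori estimates on the degenerating metrics}\label{sec:estimates}

We usually drop the index $i$, and always take it large. We first fix a small constant $\eta$, and then a much smaller $\epsilon$. The symbol $\Psi$ denotes quantities which tend to zero with $\epsilon$, uniformly in $i$. No constant depends on $i$. The constants in Sections \ref{sec:decay} and \ref{sec:fill} are also independent of $\epsilon$.

\subsection{The core}

Use coordinates $(x,y)$ on $\K$, and let $o=(0,y_0)$ with $|y_0|=1$. Call $z$ a \emph{neck point} if $(Y_i,r(z)^{-2}g,z)$ has pointed Gromov-Hausdorff distance less than $\epsilon$ from $(\K,o)$. By (R1), on any fixed large ball the rescaled curvature radius is then $\Psi$-close to $|y|$, and the metrics are smoothly $\Psi$-close away from the axis $\{y=0\}$.

Scale $Y$ and all $Y_i$ by one large constant, so that every point of $Y\setminus L$ within distance $20$ of $L$ satisfies this condition with $\epsilon/2$. Let $T\subset Y_i$ be the set of points within distance $5$ of $L$, for a metric on $Y_i\sqcup Y$ realizing the convergence. Let $\B\subset T$ be the set of points which are not neck points. By (R1), $\B$ lies in arbitrarily small neighborhoods of $L$, and $\sup_\B r\to0$. A minimum point of $r$ belongs to $\B$, so $\B\ne\emptyset$.

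Define the \emph{width}, the \emph{core} and the normalizing scale by
\[
\ell(z)=\sup_{b\in\B}\frac{r(b)^2}{r(b)+\eta\,d(z,b)},\qquad\mathcal C=T\cap\{r\le8\ell\},\qquad\lambda^4=\Vol(\mathcal C).
\]
Then $\ell$ is $\eta$-Lipschitz, $\sup\ell\to0$ and $\lambda\to0$. Every point of $T\cap\{r>\ell\}$ is a neck point. Necks with a variable inner radius are familiar from \cite{JN}. Our formula for $\ell$ is chosen to have both of the following properties.

\begin{lemma}\label{core}
\begin{enumerate}
\item $\ell(z')\le\ell(z)+\sqrt{\ell(z)d(z,z')}$ for all $z,z'$.
\item Let $\B'\subset\B$ be maximal such that the balls $B(b,r(b)/10)$ are disjoint. Then $\lambda^4\le C\sum_{b\in\B'}r(b)^7$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $t=r(b)^2/(r(b)+\eta d(z',b))\le r(b)$, and $d=d(z,z')$. Then
\[
\ell(z)^{-1}\le t^{-1}+\eta d\,r(b)^{-2}\le t^{-1}+dt^{-2}.
\]
Solving for $t$ and taking the supremum over $b$ gives 1.

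By maximality, restricting the supremum to $\B'$ changes $\ell$ by at most a bounded factor. So $\mathcal C$ is covered by the sets $B(b,\rho)\cap\{r\le Cr(b)^2/\rho\}$, with $b\in\B'$ and $\rho=2^jr(b)$, $j\ge0$. By \eqref{CN} with $s=15/4$, such a set has volume at most $Cr(b)^{15/2}\rho^{-1/2}$. Summing over $j$ gives 2.
\end{proof}

\subsection{Curvature decay}\label{sec:decay}

\begin{lemma}\label{decay}
There is $\nu\in(0,1)$ such that on $T\cap\{r>\ell\}$
\[
|Rm|\le\Psi k,\qquad k:=r^{-2}\big((\ell/r)^\nu+r^\nu\big).
\]
Moreover, for $z$ in this set, $\int_{B(z,2)\cap\{r>\ell\}}d(z,\cdot)^{-5}k\le C$.
\end{lemma}

\begin{proof}
Put $\kappa=r^2|Rm|$. Let $z$ be a neck point, and rescale so that $r(z)=1$. On $B=\bar B(z,1/2)$ the metric is $\Psi$-close to the Euclidean one, and $\kappa\le\Psi$. By (R4) and the mean value inequality,
\[
\kappa(z)^{2/3}\le(1+\Psi)\fint_B|Rm|^{2/3}\le(1+\Psi)\max_B\kappa^{2/3}\fint_{B(o,1/2)}|y|^{-4/3}.
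\]
The last average is less than one, since $|y|^{-4/3}$ is strictly superharmonic on $\R^4\setminus\{0\}$. Hence $\kappa(z)\le a\max_B\kappa$ for a universal $a<1$.

Suppose $r(z)>\ell(z)$ and $\kappa(z)>0$. Starting at $z_0=z$, let $z_{j+1}$ maximize $\kappa$ on $\bar B(z_j,r(z_j)/2)$. As $\kappa$ grows geometrically, there is a first $z_n$ outside $T\cap\{r>\ell\}$. Writing $r,\ell$ for the values at $z$, we have
\[
\kappa(z)\le\Psi a^n,\qquad2^{-n}r\le r(z_n)\le2^nr,\qquad d(z,z_n)\le2^nr.
\]
If $z_n\notin T$, then $r(z_n)\ge1$, so $2^{-n}\le r$. Otherwise Lemma \ref{core} gives $2^{-n}r\le\ell(z_n)\le2\sqrt{2^nr\ell}$, so $2^{-3n}\le4\ell/r$. This proves the first claim.

For the second, $B(z,r(z)/2)$ contributes a bounded amount. For $\rho\ge r(z)/2$, Lemma \ref{core} gives $\ell\le C\sqrt{r(z)\rho}$ on $B(z,\rho)$. So \eqref{CN} implies
\[
\rho^{-5}\int_{B(z,\rho)}k\le C(r(z)/\rho)^{\nu/2}+C\rho^\nu,
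\]
and the sum over dyadic $\rho$ is bounded.
\end{proof}

\subsection{Replacing the core by an orbifold}\label{sec:fill}

By \eqref{CN}, every ball of radius $\rho$ contains a point with $r\ge c_0\rho$. Take $\eta\le10^{-5}\min(c_0,1)$. Then every $z\in T$ with $r(z)\le2\ell(z)$ is within $8\ell(z)/c_0$ of the level set $\{r=2\ell\}$. This level set consists of neck points. Comparing with $\K$, we see that every point of $\mathcal C$ is in fact within $7\ell$ of it.

Choose a maximal set of points $z_a\in\{r=2\ell\}$ with $d(z_a,z_b)\ge\min(\ell_a,\ell_b)$, where $\ell_a=\ell(z_a)$. The balls $B_a=B(z_a,20\ell_a)$ have bounded overlap, and the balls of half their radius cover $\mathcal C$. Fix a smooth partition of unity $\varrho_a$ on $\mathcal C$, subordinate to the $B_a$, with $|\nabla\varrho_a|\le C/\ell_a$. Put $O=T\cap\{r>4\ell\}$.

\begin{proposition}\label{filling}
There is a Riemannian orbifold $\tilde T$, containing $O$ isometrically as an open subset with compact complement, and a smooth map $\Pi:T\to\tilde T$, such that:
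\begin{enumerate}
\item There are orbifold charts $F_a:U_a\to\{|x|,|y|<99\}\subset\K$ of bounded overlap, in which $\ell_a^{-2}\tilde g$ is $\Psi$-close to the flat metric in $C^3$. The parts $\{|x|<10,\ |y|<9/2\}$ of these charts cover $\tilde T\setminus O$.
\item $\Pi$ is the identity on $O$, $|d\Pi|\le C$, and $\Pi(B_a\setminus O)\subset F_a^{-1}\{|x|<50,\ |y|<9/2\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Start with $W_0=T\cap\{r>2\ell\}$. Each $z_a$ is a neck point, so (R1) gives an open embedding $F_a$ into $\K$ of the part of $W_0$ which lies over $\{|x|,|y|<100\}$ at scale $\ell_a$, with $F_a(z_a)\in\{x=0\}$. The missing part of its image is a tube inside $\{|y|<2.1\}$. In scale invariant $C^5$-norms,
\begin{itemize}
\item[$(*)$] $\ell_a^2F_a^*g_\K$ is $\Psi$-close to the metric, and each transition map $F_bF_a^{-1}$ is $\Psi$-close to a homothety $H_{ba}$ of $\K$.
\end{itemize}
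The $H_{ba}$ come from Gromov-Hausdorff approximations on much larger balls, so they satisfy the cocycle condition up to $\Psi$.

We fill in the tubes by the patching argument of Cheeger's finiteness theorem \cite{Ch}. Color the indices with a bounded number $n$ of colors, so that charts of the same color are disjoint. Suppose that $W_{j-1}$ has been built, with charts satisfying $(*)$. For each $a$ of color $j$, attach a copy $D_a$ of $\{|x|<10,|y|<3\}$ along $F_a$. Near $D_a$ the result is the open subset $\operatorname{im}F_a\cup D_a$ of $\K$. It is therefore a Hausdorff orbifold, and $F_a$ extends tautologically.

Remove a collar of width $\ell/100n$ from the inner edge of $W_{j-1}$ and from the edge of each new $D_a$, and let $W_j$ be the union of what remains. On $W_j$ there is a partition of unity subordinate to $W_{j-1}$ and the $D_a$, with bounded scale invariant derivatives. Use it to interpolate between the old metric and $\ell_a^2g_\K$, and between $F_b$ and $H_{ba}F_a$. The second interpolation is done equivariantly in $\R^7$. The objects being interpolated are $\Psi$-close, so the new $F_b$ are embeddings satisfying $(*)$, after a similar shrinking of their range. The origins of the charts are $2$-dense along the axis of each chart. Hence after $n$ steps no holes remain, and $\tilde T=W_n$ satisfies 1.

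Let $\tilde L$ be the singular locus of $\tilde T$. On $\{r\le3\ell\}$, let $\Pi(z)$ be the center of mass in $\tilde L$ of the points $F_a^{-1}(0)$ with weights $\varrho_a(z)$. The set $\{r\ge3\ell\}$ is contained in $\tilde T$. On $\{3\ell\le r\le3.5\ell\}$, interpolate geodesically in $\tilde L$ between the center of mass and the nearest point projection to $\tilde L$. On $\{3.5\ell\le r\le4\ell\}$, interpolate along normal geodesics between this projection and the identity. All points involved are at distance $O(\ell)$, and we can use smooth cutoffs with gradient $O(1/\ell)$. This gives 2.
\end{proof}

Locally $\Pi$ lifts smoothly to the orbifold charts, so it pulls back smooth forms to smooth forms. The distances $d$ and $\tilde d$ are comparable on $O$: the map $\Pi$ is Lipschitz, and a path through $\tilde T\setminus O$ can be moved into $O$ chart by chart. Extend $r|_O$ to a function $\tilde r$ on $\tilde T$ which is comparable to $\ell_a$ on $U_a$. Then $|\widetilde{Rm}|\le\Psi\tilde r^{-2}$.

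Let $\chi$ be a smooth function with $\chi=0$ on $\{r\le5\ell\}$, $\chi=1$ on $\{r\ge6\ell\}$ and $|\nabla\chi|\le C/\ell$. We regard it as a function on both $T$ and $\tilde T$. Fix $p\in O$ within distance one of $L$. Let $\tilde B\subset\tilde T$ be the ball of radius $c_1$ about $p$, where the constant $c_1$ is so small that $\tilde B\cap O\subset B(p,1/4)$.

\begin{lemma}\label{analysis}
For functions $f$ compactly supported in $\tilde B$,
\begin{equation}\label{SH}
\norm{f}_{L^{14/5}}^2+\int\tilde r^{-2}f^2\le C\int|\nabla f|^2 .
\end{equation}
If $\epsilon$ is small, every closed and coclosed form $\gamma$ on $\frac12\tilde B$ satisfies $\sup_{\frac14\tilde B}|\gamma|\le C\norm{\gamma}_{L^2}$.
\end{lemma}

\begin{proof}
Let $f_a$ be the average of $f$ over $U_a$. The function $f'=\chi f+(1-\chi)\sum\varrho_af_a$ on $Y_i$ is supported in $B(p,1)$. The Poincar\'e inequality in the charts gives $\norm{\nabla f'}_{L^2}\le C\norm{\nabla f}_{L^2}$. Applying (R3) and Lemma \ref{hardy} to $f'$ bounds the part of the left side of \eqref{SH} coming from $\{r\ge6\ell\}$. For the rest, sum the chart inequalities
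\[
\norm{f}^2_{L^{14/5}(U_a)}+\ell_a^{-2}\int_{U_a}f^2\le C\int_{U_a}|\nabla f|^2+C\int_{U_a\cap\{r\ge6\ell\}}r^{-2}f^2 .
\]

The Sobolev inequality implies the Gaussian upper bound for the Dirichlet heat kernel of $\tilde B$ \cite{SC}. Hence its Green function satisfies $G\le C\tilde d^{\,-5}$. We claim that
\begin{equation}\label{kato}
\sup_z\int_{\tilde B}G(z,\cdot)|\widetilde{Rm}|\le\Psi .
\end{equation}
For each chart,
\[
\int_{U_a}\tilde d(z,\cdot)^{-5}|\widetilde{Rm}|\le\Psi\int_{U_a\cap O}\tilde d(z,\cdot)^{-5}k,
\]
since $k\ge c\ell_a^{-2}$ on $U_a\cap O$, which is a definite fraction of $U_a$. So for $z\in O$ the claim follows from Lemma \ref{decay}. For $z\notin O$, the boundedly many charts near $z$ contribute $\Psi$. In the remaining integral we may replace $z$ by a point of $O$ in the same chart.

By the Bochner formula, $\Delta|\gamma|\ge-Q|\gamma|$ with $Q=C|\widetilde{Rm}|$. By \eqref{kato} and a Neumann series, there is a solution $1\le w\le2$ of $\Delta w+Qw=0$ on $\tilde B$. Then $\operatorname{div}(w^2\nabla(|\gamma|/w))\ge0$, and Moser iteration based on \eqref{SH} gives the supremum bound.
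\end{proof}

\subsection{Hessian estimate}

\begin{proposition}\label{hessian}
For small fixed $\epsilon$ there is $c_2>0$ with the following property. If $u$ is harmonic on $B(p,1)$ with $|u|\le1$, then on $B(p,c_2)$
\[
|\nabla^2u|\le C+h,\qquad\text{where}\quad\int_{B(p,c_2)}h^2\le C\lambda^4 .
\]
\end{proposition}

\begin{proof}
By (R3), the forms $\beta,\beta'$ of Lemma \ref{energy} are bounded on $B(p,1/2)$. We first find the bounded part of $d\beta$ by working on $\tilde T$. On $\tilde B$ put
\[
\tau=d(\chi\beta)+*d(\chi\beta')=d\chi\wedge\beta+*(d\chi\wedge\beta').
\]
Then $d^*d(\chi\beta)=d^*\tau$. The form $\tau$ is supported in $\{5\ell\le r\le6\ell\}$, and $\norm{\tilde r\tau}_{L^2}\le C\lambda^2$.

By the Weitzenb\"ock formula and \eqref{SH}, compactly supported forms on $\tilde B$ satisfy
\[
\int|d\xi|^2+|d^*\xi|^2\ge(1-\Psi)\int|\nabla\xi|^2.
\]
So there is a 3-form $\xi\in W^{1,2}_0(\tilde B)$ with $(dd^*+d^*d)\xi=\tau$. Pairing with $\xi$ and using \eqref{SH} again gives $\norm{\nabla\xi}_{L^2}\le C\lambda^2$. The 2-form $\sigma=d^*\xi$ therefore satisfies
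\[
\norm{\sigma}_{L^2}\le C\lambda^2,\qquad d^*\sigma=0,\qquad d^*d\sigma=d^*\tau .
\]
Put $\hat\beta=\chi\beta-\sigma$ and $\hat\gamma=d\hat\beta$. Then $\hat\gamma$ is closed and coclosed. Since $\hat\beta$ is bounded in $L^2$, the Caccioppoli inequality bounds $\hat\gamma$ in $L^2(\frac12\tilde B)$. By Lemma \ref{analysis}, $|\hat\gamma|\le C$ on $\frac14\tilde B$.

Now return to $Y_i$. Choose $c_2$ so that $\Pi$ maps $B'=B(p,2c_2)$ into $\frac14\tilde B$, and put $\delta\beta=\beta-\Pi^*\hat\beta$. On $O$ this equals $(1-\chi)\beta+\sigma$, and off $O$ it equals $\beta+\Pi^*\sigma$. The form $\sigma$ is harmonic on a $c\ell_a$-neighborhood of $\Pi(B_a\setminus O)$, so interior estimates give $\int_{B_a\setminus O}|\Pi^*\sigma|^2\le C\int_{U_a}|\sigma|^2$. Summing over $a$, we get
\[
\int_{B'}|\delta\beta|^2\le C\lambda^4 .
\]

The form $e=*\Pi^*\hat\gamma-\Pi^*(\tilde*\hat\gamma)$ is bounded and supported in $\mathcal C$. Both $*d\beta$ and $\Pi^*(\tilde*\hat\gamma)$ are closed, and therefore so is $*d(\delta\beta)+e$. Let $\zeta$ be a cutoff supported in $B'$ and equal to one on $B(p,c_2)$. By Stokes' theorem,
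\[
\int d(\zeta^2\delta\beta)\wedge*d(\delta\beta)=-\int d(\zeta^2\delta\beta)\wedge e .
\]
The Cauchy-Schwarz inequality now gives
\[
\int\zeta^2|d(\delta\beta)|^2\le C\int_{B'}\big(|\delta\beta|^2+|e|^2\big)\le C\lambda^4 .
\]
Since $d\beta=\Pi^*\hat\gamma+d(\delta\beta)$, Lemma \ref{energy} shows that $h=C|d(\delta\beta)|$ has the required properties.
\end{proof}

\subsection{Projection and blow-up limits}\label{sec:projection}

Near any $q\in L$ there are three harmonic functions on $Y$ which restrict to coordinates on $L$. They are obtained by symmetrizing harmonic coordinates in an orbifold chart. Each is a limit of harmonic functions on balls in $Y_i$. Indeed, cut the function off at a distance $t_i$ from $L$, with $t_i\to0$ slowly, and transplant it to $Y_i$. By Lemma \ref{hardy} its Laplacian tends to zero in $W^{-1,2}$, so we may correct it by solving a Dirichlet problem. The convergence is locally uniform by (R3), and smooth away from $L$.

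Cover $L$ by finitely many such coordinate systems $x^m$, on balls where Proposition \ref{hessian} applies. Embed $L$ in some $\R^N$. Using a partition of unity, write the embedding as $\sum_mf_m\circ x^m$, with $f_m$ smooth and compactly supported in the coordinate domain. Form the same sum on $Y_i$, and compose it with the nearest point projection to $L$. On a tube $T'\subset T$ of fixed radius, this defines a smooth map
\[
\pi:T'\to L,\qquad|d\pi|\le C,
\]
whose limit restricts to the identity on $L$.

Let $h$ be the sum of the corresponding functions from Proposition \ref{hessian}, extended by zero. The Hessian of a harmonic function satisfies $\Delta\nabla^2u=Rm*\nabla^2u$. So interior estimates give
\begin{equation}\label{piHess}
|\nabla d\pi|^2(z)\le C+C\fint_{B(z,r(z)/2)}h^2,\qquad\int h^2\le C\lambda^4 .
\end{equation}
We measure the failure of $\pi$ to split the metric near $z$ by
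\[
P(z)=\int\frac{h(z')\,dz'}{(d(z,z')+r(z))^6}.
\]
Since $r$ is 1-Lipschitz, and by Lemma \ref{hardy},
\begin{equation}\label{P}
|\nabla P|\le12P/r,\qquad\int_{T'}r^{-2}P^2\le C\lambda^4 .
\end{equation}

\begin{lemma}\label{blowup}
Suppose $z_i\to q\in L$, $P(z_i)\to0$, and $r(z_i)\le s_i\to0$. Then a subsequence of $(Y_i,s_i^{-2}g_i,z_i)$ converges to $T_qL\times X$, where $X$ is $\R^4/\pm1$ or an Eguchi-Hanson space. The factor $T_qL$ is associative with its given orientation, and the rescaled maps $\pi$ converge to the projection onto it.
\end{lemma}

\begin{proof}
Let $A$ be one of the functions $\langle\nabla u,\nabla u'\rangle$ or $\phi(\nabla u,\nabla u',\nabla u'')$, formed from the harmonic functions which define $\pi$ near $q$. Then $|\nabla A|\le C(1+h)$. For $r(z_i)\le s\le s_0$, with $s_0$ small and fixed, the Poincar\'e inequality on dyadic balls gives
\[
\fint_{B(z_i,s)}\Big|A-\fint_{B(z_i,s_0)}A\Big|\le C\big(s_0+P(z_i)\big).
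\]
The functions $A$ are bounded, and converge away from $L$ to a smooth function $A_\infty$ on the orbifold. Let $i\to\infty$ and then $s_0\to0$. On the rescaled spaces we get $A\to A_\infty(q)$ in $L^1_{loc}$. The gradients of the limiting harmonic functions at $q$ span $T_qL$. So (R1) gives the splitting and the last two assertions.

By the Bishop-Gromov inequality and volume convergence, every ball in the limit has at least half the Euclidean volume. If the limit has a singular point, its density there is at most $1/2$ by (R2). The limit is then a cone by (R1), and equals $\K$. Otherwise $X$ is smooth and hyperk\"ahler. By (R2) it is ALE, with a group of order at most two. It is not flat, because $r(z_i)\le s_i$. Hence it is an Eguchi-Hanson space.
\end{proof}

\section{Convergence to a $\Z_2$-harmonic 1-form}\label{sec:convergence}

\subsection{Period forms}

Fix a small universal $\delta_0>0$. A \emph{bolt} is a minimal 2-sphere $S$ in a fiber of $\pi$ with the following property: after rescaling $S$ to unit area, the data $(\phi,\pi,S)$ are $\delta_0$-close in $C^{10}$, on a neighborhood of radius $1/\delta_0$, to $\R^3\times X_{EH}$ with its projection and zero section.

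On a bolt, $r$ is comparable to $\operatorname{Area}(S)^{1/2}$, and $r^2|Rm|\ge1/2$. So bolts lie in $\B$. Let $\Omega\subset L$ be the set of $q$ for which $\pi^{-1}(q)$ contains a bolt with $\max_SP<\delta$. The constant $\delta$ is chosen in the next lemma.

\begin{lemma}\label{bolts}
If bolts $S_i\subset Y_i$ satisfy $\max_{S_i}P\to0$, then the rescaled data $(\phi,\pi,S_i)$ subconverge smoothly to the model. For $\delta$ small and $i$ large:
\begin{enumerate}
\item The set $\Omega$ is open. The bolt $S_q$ in its definition is unique, and depends smoothly on $q$ with bounded velocity.
\item The function $\bar P(q)=\max_{S_q}P$ has compact sublevel set $\{\bar P\le\delta/2\}\subset\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma \ref{blowup} with $z_i\in S_i$ and $s_i=r(z_i)$. The cone is excluded, since $r^2|Rm|\ge1/2$ at $z_i$. So the convergence is smooth, and $S_i$ tends to a closed minimal surface in $X_{EH}$, which must be the zero section.

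It follows that for small $\delta$ and large $i$, all bolts with $\max P<\delta$ are as close to the model as we wish. By strict stability and the implicit function theorem, each extends to a locally unique smooth family of bolts with bounded velocity, over a ball of radius comparable to $r$. This gives openness. It also gives 2, because $r$ has a positive minimum for each $i$.

It remains to prove uniqueness. If it fails for all $\delta$ and arbitrarily large $i$, there are distinct bolts $S_i,S_i'$ in a common fiber, on which $P\to0$. Choose points $z_i,z_i'$ on them, and apply Lemma \ref{blowup} with $s_i=r(z_i)+d(z_i,z_i')\to0$. Suppose that the limit is $\K$. Both points converge to the axis, as $r^2|Rm|\ge1/2$ there, and they have the same projection. So $r(z_i)/s_i$ and $d(z_i,z_i')/s_i$ both tend to zero, which is absurd. The limit is therefore smooth, and both bolts converge to the same zero section. By local uniqueness they coincide for large $i$, a contradiction.
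\end{proof}

Put $s(q)=\operatorname{Area}(S_q)^{1/2}$, so that $\sup s\to0$. Let $\theta$ and $\theta'$ be the fiber integrals of $\phi$ and $\psi$ over the family $S_q$. By Stokes' theorem,
\begin{equation}\label{closed}
d\theta=0,\qquad d\theta'=0\qquad\text{on }\Omega .
\end{equation}
The gradient of $\theta$ involves the acceleration of the spheres. To avoid estimating it, we also use the 1-form
\[
\alpha(\xi)=\int_{S_q}\iota_{(d\pi)^*\xi}\,\phi,\qquad\xi\in T_qL,
\]
where $(d\pi)^*$ is the metric adjoint. The triple $(\theta,\theta',\alpha)$ is defined up to a common sign, the orientation of $S_q$. In the model $\alpha=\theta$. So \eqref{model} and Lemma \ref{bolts} give
\begin{equation}\label{compare}
|\theta-\alpha|+|\theta'-*\alpha|+\big||\alpha|-s^2\big|\le\varpi s^2 .
\end{equation}
Here $\varpi\le1/2$ on $\Omega$, and $\varpi$ is arbitrarily small where $\bar P$ is small, once $i$ is large.

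Choose a smooth function $\chi_0$ with values in $[0,1]$, equal to one on $[0,\delta/4]$ and to zero on $[\delta/2,\infty)$. Define
\[
v_i=\lambda^{-2}\chi_0(\bar P)\,\alpha,
\]
extended by zero. By Lemma \ref{bolts}, this is a Lipschitz section of $T^*L/\pm1$ over all of $L$.

\begin{proposition}[Almost harmonic 1-forms]\label{almost}
We have $\int_L|v_i|^2+|\nabla v_i|^2\le C$, and
\[
\int_\Omega|\lambda^{-2}\theta-v_i|^2+|\lambda^{-2}\theta'-*v_i|^2\to0 .
\]
\end{proposition}

\begin{proof}
Let $N_q=\bigcup_{z\in S_q}B(z,r(z)/2)$. This is contained in $\mathcal C$, because $S_q\subset\B$. If $z\in N_q$, then $r(z)$ is comparable to $s(q)$, and $d(q,\pi(z))\le Cr(z)$. So for $f\ge0$, Fubini's theorem gives
\[
\int_\Omega s(q)^4\fint_{N_q}f\;dq\le C\int_{\mathcal C}f .
\]
Apply this to $1$, $h^2$ and $r^{-2}P^2$, and use \eqref{piHess} and \eqref{P}:
\begin{equation}\label{three}
\int_\Omega s^4\Big(1+\fint_{N_q}h^2\Big)+\int_\Omega s^2\bar P^2\le C\lambda^4 .
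\end{equation}

Let $\xi$ be a smooth vector field on $L$. The differential of $\alpha(\xi)$ is the fiber integral of $d(\iota_{(d\pi)^*\xi}\phi)$. Since $\phi$ is parallel, this 3-form is bounded by $C(1+|\nabla d\pi|)\norm{\xi}_{C^1}$. The spheres have bounded velocity, so \eqref{piHess} and \eqref{P} give
\[
|\nabla\alpha|^2\le Cs^4\Big(1+\fint_{N_q}h^2\Big),\qquad|\alpha|^2|\nabla\bar P|^2\le Cs^2\bar P^2 .
\]
The first claim now follows from \eqref{three}. For each fixed $\delta'>0$, \eqref{three} also gives
\[
\int_{\{\bar P>\delta'\}}s^4\le C\delta'^{-2}(\sup s)^2\lambda^4=o(\lambda^4).
\]
On the rest of $\Omega$ use \eqref{compare}, and then let $\delta'\to0$.
\end{proof}

\begin{proposition}[Non-vanishing]\label{nonzero}
We have $\liminf_i\int_L|v_i|^2>0$.
\end{proposition}

\begin{proof}
We claim that there are $\delta',c>0$ such that the following holds for large $i$. If $b\in\B$ and $P(b)\le\delta'$, then every $q\in B(\pi(b),r(b))$ lies in $\Omega$ and satisfies
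\begin{equation}\label{claim}
\bar P(q)\le\delta/4,\qquad c\,r(b)\le s(q)\le r(b)/c,\qquad d(b,S_q)\le r(b)/c .
\end{equation}
If not, take counterexamples $b_i$ with $\delta',c\to0$, and apply Lemma \ref{blowup} with $s_i=r(b_i)$. If the limit were $\K$, the base point would be at distance one from the axis, and $b_i$ would eventually be a neck point. So the limit is $\R^3\times X_{EH}$. The implicit function theorem then produces bolts satisfying \eqref{claim} for a fixed $c>0$, where the bound on $\bar P$ follows from \eqref{P}. This contradiction proves the claim.

By \eqref{P}, the points $b\in\B'$ with $P(b)>\delta'$ satisfy
\[
\sum r(b)^7\le C\delta'^{-2}\big(\sup_\B r\big)^2\int r^{-2}P^2=o(\lambda^4).
\]
For each remaining $b\in\B'$, \eqref{compare} and \eqref{claim} give $r(b)^7\le C\lambda^4\int_{B(\pi(b),r(b))}|v_i|^2$. These balls in $L$ have bounded overlap. Indeed, if one of them contains $q$, then $B(b,r(b)/10)$ has radius comparable to $s(q)$ and lies within $Cs(q)$ of $S_q$, and the balls $B(b,r(b)/10)$ are disjoint. Lemma \ref{core} now yields
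\[
\lambda^4\le C\lambda^4\int_L|v_i|^2+o(\lambda^4).\qedhere
\]
\end{proof}

\subsection{The weak limit}

In local coordinates we regard a section of $T^*L/\pm1$ as a two-valued function with opposite sheets, and use the Sobolev theory of \cite{DS}. For a $W^{1,2}$ section $v$, the tensor $v\otimes\nabla v$ is single-valued and integrable.

\begin{lemma}\label{calculus}
\begin{enumerate}
\item If $v_i\to v$ in $L^2$ with bounded energy, then $v_i\otimes\nabla v_i\to v\otimes\nabla v$ as distributions.
\item For a $W^{1,2}$ section over a domain in Euclidean $\R^3$, we have in distributions
\[
|\nabla v|^2-|dv|^2-|d^*v|^2=\sum_{j,k}\partial_j(v_k\partial_kv_j-v_j\partial_kv_k).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Both claims concern the pullbacks of the even 1-forms $a=v_k\,dv_j$ on $\R^3$. The first says that $v_i^*a\to v^*a$, and the second follows from $d(v^*a)=v^*da$.

Multiply $a$ by a radial cutoff which equals one on $\{t\le|v|\le1/t\}$, has compact support in $\R^3\setminus\{0\}$, and has gradient at most $C/|v|$. The product is a finite sum of terms $f\,df'$, with $f,f'$ smooth and compactly supported on $(\R^3\setminus\{0\})/\pm1$. For such terms, both claims are standard facts about scalar Sobolev functions. Let $E_t=\{0<|v|<t\}\cup\{|v|>1/t\}$. The cutoff changes $v^*a$ by at most $\norm{v}_{L^2(E_t)}\norm{\nabla v}_{L^2}$ in $L^1$, and this tends to zero with $t$, uniformly along an $L^2$-convergent sequence of bounded energy. It changes $v^*da$ by at most $C\int_{E_t}|\nabla v|^2$, which also tends to zero.
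\end{proof}

By Propositions \ref{almost} and \ref{nonzero} and the Rellich theorem for multivalued functions \cite{DS}, a subsequence of $v_i$ converges in $L^2$ to a non-zero $W^{1,2}$ section $\V$.

\begin{lemma}\label{weak}
We have $d\V=0$ and $d^*\V=0$ almost everywhere.
\end{lemma}

\begin{proof}
Let $\xi$ be a smooth vector field and $\zeta$ a smooth 1-form on $L$. The 2-form $v_i(\xi)\,\zeta\wedge(v_i-\lambda^{-2}\theta)$ is single-valued, Lipschitz and compactly supported in $\Omega$. By Stokes' theorem and \eqref{closed},
\[
\int v_i(\xi)\,\zeta\wedge dv_i=\int d\big(v_i(\xi)\zeta\big)\wedge(v_i-\lambda^{-2}\theta).
\]
The right side tends to zero by Proposition \ref{almost}. By Lemma \ref{calculus}, the left side tends to $\int\V(\xi)\,\zeta\wedge d\V$. Thus $\V\otimes d\V=0$. Since $\nabla\V=0$ almost everywhere on $\{\V=0\}$, we get $d\V=0$. The same argument, with $*v_i-\lambda^{-2}\theta'$ and a function $\zeta$, gives $d^*\V=0$.
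\end{proof}

\subsection{Regularity of the limit}

The last step is the competitor argument of Esfahani-Li \cite[Section 4.5]{EL}, applied directly to the limit.

\begin{lemma}\label{holder}
The section $\V$ is a $\Z_2$-harmonic 1-form.
\end{lemma}

\begin{proof}
Work in normal coordinates at a point of $L$, with Euclidean norms and operators. Put $D(\rho)=\int_{B_\rho}|\nabla\V|^2$. Lemma \ref{weak} gives $|d\V|+|d^*\V|\le C\rho(|\nabla\V|+|\V|)$ on $B_\rho$.

For almost every $\rho$, let $w$ be a two-valued Dirichlet minimizer on $B_\rho$ with the boundary values of $\V$. Its average is harmonic and vanishes on the boundary, so its sheets are opposite. By \cite[Prop. 3.10]{DS}, there is a universal $\gamma\in(0,1/2)$ with
\[
\int_{B_\rho}|\nabla w|^2\le(1-\gamma)\rho D'(\rho).
\]
Extend $w$ by $\V$ outside $B_\rho$. By the second part of Lemma \ref{calculus}, the integral over $B_\rho$ of $|\nabla v|^2-|dv|^2-|d^*v|^2$ is the same for $v=w$ and $v=\V$. Hence
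\[
D(\rho)\le\int_{B_\rho}|\nabla w|^2+\int_{B_\rho}\big(|d\V|^2+|d^*\V|^2\big)\le(1-\gamma)\rho D'(\rho)+C\rho^2 .
\]
Integration gives $D(\rho)\le C\rho^{1+\gamma}$, uniformly in the center. By the Campanato-Morrey theorem \cite[Prop. 2.14]{DS}, $\V$ is H\"older continuous. Near a point where $\V\ne0$, it therefore has a continuous $W^{1,2}$ lift. This lift is weakly closed and coclosed, hence smooth.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
The existence of $\V$ and assertion 1 follow from Lemma \ref{holder} and Proposition \ref{almost}. By \eqref{three}, $\lambda^{-4}\int_\Omega s^4\bar P^2\to0$. Pass to a subsequence along which $\lambda^{-2}\theta\to\V$ and $\lambda^{-4}s^4\bar P^2\to0$ almost everywhere. At almost every $q$ with $\V(q)\ne0$, we then have $q\in\Omega_i$ for large $i$, the ratio $s(q)/\lambda$ is bounded above and below, and $\bar P(q)\to0$. Assertion 2 follows from Lemma \ref{bolts}.
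\end{proof}

\section{Open questions}\label{sec:questions}

\begin{question}[Other ADE singularities]
If the transverse singularity is $\C^2/\Gamma$, do the periods converge to a harmonic 1-form with values in the Cartan subalgebra modulo the Weyl group?
\end{question}

The proof of Proposition \ref{hessian} makes little use of the group. The difficulty lies in Section \ref{sec:convergence}: the blow-up limits may be partial resolutions, whose periods cannot be read off from a single family of spheres.

\begin{question}[Sufficiency]
Which $\Z_2$-harmonic 1-forms on $L$ arise from $A_1$ degenerations?
\end{question}

In the setting of \cite{JK}, all nowhere vanishing forms do. Along a smooth non-degenerate branch locus, one expects to glue in the metric of \cite{Li1}.

\begin{question}[Stronger convergence]
Does $\Omega_i$ eventually contain each compact subset of $\{\V\ne0\}$, with smooth convergence of the periods there?
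\end{question}

Our estimates control the exceptional set only in an integral sense. In the setting of \cite{EL} uniform convergence can fail, so a positive answer would need an additional ingredient.

\setcounter{theorem}{0}\refstepcounter{theorem}\label{mainthm}

\end{document}
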